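\documentclass[12pt,a4paper]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fK}{\mathfrak K}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fk}{\mathfrak k}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\Cc}{\mathrm C_{\mathrm c}^\infty(\R)}
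\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lm}{lm}
\DeclareMathOperator{\Ep}{Ep}

\begin{document}

\title{An entropic proof of the approach to equilibrium\\
for quantum lattice systems\\
coupled to heat baths with arbitrary strength}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{s:Intro}

A quantum system with Hamiltonian $H$ in contact with a heat bath of
inverse temperature $\beta$ is usually modeled by a Lindblad equation
\begin{equation}\label{eq:I.Lind}
 \dot\rho=\ii[\rho,H]+\cL\rho .
\end{equation}
If $\cL$ satisfies detailed balance, the relative entropy with respect
to the Gibbs state decreases along solutions \cite{Spo78}.
Mittnenzweig and Mielke \cite{MiM17} and, independently, Carlen and
Maas \cite{CaM17} showed that $\cL$ generates a gradient flow of this
functional. However, \eqref{eq:I.Lind} is only an effective equation.
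The joint evolution of system and bath is reversible and is generated
by
\begin{equation}\label{eq:I.Ham}
 H_{\mathrm{tot}}=H+H_{\mathrm{bath}}+\lambda V .
\end{equation}
Davies \cite{Dav74} derived \eqref{eq:I.Lind} from \eqref{eq:I.Ham} for
a fixed finite system in the limit $\lambda\to0$. For a macroscopic
body the situation is the opposite one, since $\lambda$ is fixed and
the volume tends to infinity.

Our purpose is to prove that in this situation the Hamiltonian dynamics
itself drives the system to thermal equilibrium. We take for $H$ any
translation-invariant Hamiltonian of finite range for spins or fermions
on $\Z^d$, and we attach free Fermi gases to each site. We assume that
the form factors of the coupling are smooth and have no zeros, and that
no observable of the system is hidden from the baths, see (A1)--(A3) in
Section \ref{su:Setup}. Let $\omega_t$ be the state at time $t$ if the
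baths start in equilibrium and the system starts in an arbitrary
translation-invariant state. Theorem \ref{th:Main} says that, in every
dimension, for every $\beta>0$, and for every $\lambda\neq0$,
\begin{equation}\label{eq:I.Main}
 \text{\emph{all limit points of $\omega_t$ for $t\to\infty$ are
 $\beta$-KMS states of $H_{\mathrm{tot}}$.}}
\end{equation}
The result is uniform in finite volumes. The total time which the
spatially averaged state of a large cube spends outside a given
neighborhood of the KMS states is bounded by a constant that depends
neither on the cube nor on the initial state. There is no small
parameter, no Markov approximation, no time average, and no assumption
on spectral gaps or decay of correlations. Phase coexistence is
allowed. In dimension one, and at high temperature in any dimension, it
follows that $\omega_t$ converges. The Hubbard, Heisenberg, and
transverse-field Ising models are among the examples.

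Return to equilibrium under Hamiltonian dynamics has been studied since
\cite{Rob73}. For a finite system coupled to a free field it was
established in \cite{JaP96,BFS00,DeK11} for $0<|\lambda|<\lambda_0$.
These proofs perturb around the discrete spectrum of $H$ and do not
give a $\lambda_0$ that is uniform in the volume. Scattering methods
cover small localized perturbations of a Fermi gas \cite{BoM83,FMU03},
and \cite{JaP98} treats finitely many classical particles without a
small parameter. An extended system prepared out of equilibrium is not
a localized disturbance, as it has to dissipate an extensive amount of
free energy. This is the problem of \emph{approach} to equilibrium, for
which we refer to \cite{JPT24}. On the level of Lindblad equations much
is known by now. For the quasi-local generators of \cite{CKG23} and
their relatives, the entropy decays at a volume-independent rate in one
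dimension and at high temperature \cite{CDL26,GGW26}. But the link
between such generators and \eqref{eq:I.Ham} is again an approximation
for vanishing coupling \cite{ScA25}. We know of no earlier proof of
\eqref{eq:I.Main} for a general interacting $H$ at a fixed
$\lambda\ne0$, even for small $\lambda$ and high temperature.

The KMS condition for a state $\varphi$ and a dynamics $\alpha$ reads
\begin{equation}\label{eq:I.KMS}
 \varphi(AB)=\varphi\big(B\,\alpha_{\ii\beta}(A)\big)
 \quad\text{for all }B .
\end{equation}
The operators $A$ with this property form an algebra, so it is enough
to check it on generators. We use the incoming and the outgoing fields
of the baths, which together generate all observables, see Proposition
\ref{pr:Generate}. The incoming fields satisfy \eqref{eq:I.KMS} because
of the way the baths are prepared. The difficulty lies with the
outgoing fields, which have been scattered by an infinite interacting
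system.

Here the gradient structure of \cite{MiM17} enters, as a tool rather
than as a model. Let $Q$ create an outgoing wave packet with energies
close to $\theta/\beta$, and let $\cM_Q$ be the elementary Lindblad
operator built from $Q$. The generalized miracle identity of
\cite{MiM17} gives, along $\dot\rho=\cM_Q\rho$ and for $\|B\|\le1$,
\begin{equation}\label{eq:I.EP}
 -\frac{\mathrm d}{\mathrm dt}\cH(\rho|\sigma)\ \ge\
 \frac1c\,\big|\Tr\rho\big(\ee^{\theta/2}QB-\ee^{-\theta/2}BQ\big)\big|^2
 -c\,\big\|[Q,\log\sigma]-\theta Q\big\|^2 ,
\end{equation}
where $\cH$ is the relative entropy, $\sigma$ is the uncoupled thermal
state, and $c=\cosh(\theta/2)$. Thus every violation of
\eqref{eq:I.KMS} can be used to lower the relative entropy. We apply
these auxiliary flows to the emitted packets in the order of their
emission. By causality, damping an early packet hardly changes the
violation seen by a later one. Since only a bounded amount of relative
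entropy per site is available, violations cannot persist. It is
essential that the last term in \eqref{eq:I.EP} is quadratic in the
spectral width of the packet.

Section \ref{s:Model} introduces the model and the asymptotic fields,
and Section \ref{s:Main} contains the entropy argument and the main
theorem. In Section \ref{s:Clausius} we show that baths of different
temperatures produce entropy at a strictly positive rate, again for any
coupling strength. Section \ref{s:Exa} is devoted to criteria for
convergence and to examples.

Our results have three limitations. The main theorem contains a
compactness step and gives no rate. For initial states without
translation invariance it describes spatial averages only. Finally, the
baths are fermionic, so that all couplings are bounded.

\section{Quantum lattice systems coupled to heat baths}
\label{s:Model}

\subsection{Notation and assumptions}
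\label{su:Setup}

Each site $x\in\Z^d$ carries a spin with $q\ge1$ states, $q'\ge0$
fermionic modes $c_{x,i}$, and $m\ge1$ baths. The observables form the
$\mathrm C^*$-algebra
\[
 \fA=\Big(\bigotimes_{x\in\Z^d}\C^{q\times q}\Big)\otimes
 \mathrm{CAR}\Big(\ell^2(\Z^d)\otimes\big(\C^{q'}\oplus
 \mathrm L^2(\R)^m\big)\Big).
\]
The spins and the $c_{x,i}$ generate the system algebra $\fS$. The
creation operator $a^*_{x,j}(f)$ of the $j$th bath at $x$ is linear in
$f\in\mathrm L^2(\R)$ and has norm $\|f\|$. We write $\fA_X$ and
$\fS_X$ for the subalgebras belonging to $X\subset\Z^d$ and call their
elements local if $X$ is finite. Translations are denoted by $\tau_x$,
and $A^\#$ stands for $A$ or $A^*$. The words even and odd refer to the
fermionic parity, and a state is even if it vanishes on odd elements.

The free dynamics $\alpha^0$ fixes $\fS$ and acts on the baths by
\[
 \alpha^0_t\big(a^*_{x,j}(f)\big)=a^*_{x,j}(f_t),\qquad
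 f_t(\nu)=\ee^{\ii t\nu}f(\nu).
\]
Thus $\nu\in\R$ is the one-particle energy, counted from the Fermi
level. The system Hamiltonian and the coupling are collected in one
interaction $\Phi$, which has the following form.
\begin{itemize}
\item[(A1)] The form factors $g_1,\dots,g_m\in\mathrm L^2(\R)$ are
 normalized, smooth, and have no zeros.
\item[(A2)] For finite $X$, the operator $\Phi(X)$ is an even Hermitian
 element of the $*$-algebra generated by $\fS_X$ and the
 $a_{x,j}(g_j)$ with $x\in X$. The interaction has finite range and
 satisfies $\tau_x\Phi(X)=\Phi(X{+}x)$.
\end{itemize}
For finite $\Lambda$ we set $W_\Lambda=\sum_{X\subset\Lambda}\Phi(X)$.
Adding $\ii[W_\Lambda,\cdot]$ to the generator of $\alpha^0$ defines a
group $\alpha^\Lambda$ of automorphisms of $\fA$ that leaves
$\fA_\Lambda$ invariant. For local $A$ we have
\begin{equation}\label{eq:Duhamel}
 \alpha^\Lambda_t(\alpha^0_{-t}A)=A+\int_0^t\alpha_s^\Lambda
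 \big(\ii[W_\Lambda,\alpha^0_{-s}A]\big)\dd s .
\end{equation}
The standard proof of the Lieb--Robinson bound uses only that $\Phi$ is
even, bounded, and of finite range and that $\alpha^0$ preserves every
$\fA_X$; see \cite{NSY18} for fermions and \cite{NRSS09} for unbounded
one-site terms. It provides $C,v>0$, independent of $\Lambda$, with
\begin{equation}\label{eq:LR}
 \big\|\{\alpha^\Lambda_t(A),B\}\big\|\le C|X|\,\|A\|\,\|B\|\,
 \ee^{v|t|-\dist(X,Y)}\quad\text{for odd }A\in\fA_X,\ B\in\fA_Y .
\end{equation}
It also shows that $\alpha^\Lambda_t(A)\to\alpha_t(A)$ in norm, locally
uniformly in $t$, as $\dist(0,\Z^d\setminus\Lambda)\to\infty$. The
limit $\alpha$ is a strongly continuous group that commutes with parity
and translations, and \eqref{eq:Duhamel} extends to $\Lambda=\Z^d$. A
missing superscript $\Lambda$ always means $\Lambda=\Z^d$.

Let $\fK_j$ be the $\mathrm C^*$-algebra generated by all
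$\alpha_t(a_{x,j}(f))$ with fixed $j$. Our last assumption is the
following irreducibility condition.
\begin{itemize}
\item[(A3)] The algebras $\fK_1,\dots,\fK_m$ together generate $\fA$.
\end{itemize}
Some condition of this type is needed, because a one-site observable in
$\fS$ that commutes with all $\Phi(X)$ keeps its initial distribution
forever. In the examples of Section \ref{su:Models} it is checked by
computing a few commutators.

Initially the baths of type $j$ have inverse temperature $\beta_j>0$.
This means that the baths are in the gauge-invariant quasi-free state
$\sigma^{\mathrm B}$ with the densities $(1+\ee^{\beta_j\nu})^{-1}$.
Given an even state $\rho$ of $\fS$, we let $\omega_0$ be the product
of $\rho$ and $\sigma^{\mathrm B}$ and define
\[
 \omega^\Lambda_t=\omega_0\circ\alpha^\Lambda_t,\qquad
 \overline\omega{}^\Lambda_t=\frac1{|\Lambda|}\sum_{x\in\Lambda}
 \omega^\Lambda_t\circ\tau_x,\qquad \omega_t=\omega_0\circ\alpha_t .
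\]
All these states are even. From now on a finite $\Lambda$ is a cube. If
$\rho$ is translation invariant, then
$\overline\omega{}^\Lambda_t\to\omega_t$ weakly$^*$ for each $t$ as
$|\Lambda|\to\infty$. Constants $C$ may depend on the model and on test
functions and test observables, but never on $\Lambda$, $\rho$, sites,
or times.

\subsection{Equilibrium states and relative entropy}
\label{su:KMS}

A state is $\beta$-KMS for a dynamics if \eqref{eq:I.KMS} holds for all
$A$ in a dense invariant $*$-algebra of entire analytic elements
\cite[Def.\,5.3.1]{BrR97}. We denote by $\cG_\beta$ the set of even,
translation-invariant $\beta$-KMS states of $\alpha$.

Araki's relative entropy $\cH(\psi|\varphi)\in[0,\infty]$ equals
$\Tr\psi(\log\psi-\log\varphi)$ for density matrices. It is invariant
under automorphisms, decreases under restriction to a subalgebra, and
is at most $\log C$ if $\psi\le C\varphi$, see \cite{OhP93}. We write
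$\cH_\Lambda$ for the relative entropy of the restrictions to
$\fA_\Lambda$.

We use the following facts on bounded perturbations, see \cite{Ara73},
\cite[Sec.\,5.4.1]{BrR97}, and \cite{DJP03}. Let $\gamma$ be a strongly
continuous dynamics on a $\mathrm C^*$-algebra, and add $\ii[P,\cdot]$
to its generator, where $P$ is a Hermitian element of the algebra.
There is a bijection $\varphi\mapsto\varphi^P$ between the $\beta$-KMS
states of the two dynamics, and
\begin{equation}\label{eq:Pert}
 \cH(\psi|\varphi^P)=\cH(\psi|\varphi)+\beta\psi(P)+\log Z_\varphi(P)
 \quad\text{for all states }\psi .
\end{equation}
The number $Z_\varphi(P)>0$ is given by the Dyson series
\begin{equation}\label{eq:Dyson}
 Z_\varphi(P)=\sum_{n\ge0}(-1)^n\int_{0\le s_1\le\dots\le s_n\le\beta}
 \varphi\big(\gamma_{\ii s_1}(P)\cdots\gamma_{\ii s_n}(P)\big)\dd s .
\end{equation}
The integrand is defined by analytic continuation. It is multilinear in
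its $n$ operator arguments and bounded by the product of their norms.

Our reference state $\sigma^0$ is the product of the tracial state of
$\fS$ and $\sigma^{\mathrm B}$. The relative entropy per site is
\[
 S_\Lambda(t):=|\Lambda|^{-1}\,\cH_\Lambda(\omega^\Lambda_t|\sigma^0).
\]
On $\fA_\Lambda$ we have $\omega_0\le N^{|\Lambda|}\sigma^0$ with
$N=q2^{q'}$, so $S_\Lambda(0)\le\log N$. If all $\beta_j$ equal
$\beta$, then the restriction $\sigma^0_\Lambda$ of $\sigma^0$ to
$\fA_\Lambda$ is the only $\beta$-KMS state of $\alpha^0$ on this
algebra \cite[Ex.\,5.3.2]{BrR97}. Hence
$\sigma_\Lambda:=(\sigma^0_\Lambda)^{W_\Lambda}$ is the only
$\beta$-KMS state of $\alpha^\Lambda$ on $\fA_\Lambda$.

\begin{lemma}[Bounded entropy per site]\label{le:Budget}
If all $\beta_j$ equal $\beta$, then $S_\Lambda(t)\le C$.
\end{lemma}
\begin{proof}
As $\sigma_\Lambda$ is invariant under $\alpha^\Lambda$, the quantity
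$\cH_\Lambda(\omega^\Lambda_t|\sigma_\Lambda)$ does not depend on $t$.
By \eqref{eq:Pert} this means
$|\Lambda|\,(S_\Lambda(t)-S_\Lambda(0))
=\beta\omega_0(W_\Lambda)-\beta\omega^\Lambda_t(W_\Lambda)$, and
$\|W_\Lambda\|\le C|\Lambda|$.
\end{proof}

\subsection{Incoming and outgoing fields}
\label{su:Fields}

The asymptotic fields are constructed by Cook's method, as in
\cite{Rob73,Rue00}. Their existence needs only the decay of the free
bath, and we never use asymptotic completeness. Formula
\eqref{eq:InOut} and Lemma \ref{le:Causal} below are versions of the
input--output and causality relations of \cite{GaC85}.

If $f\perp g_j$, then $a^*_{x,j}(f)$ commutes with every $\Phi(X)$ by
(A2). So for general $f$ we have
\[
 \ii[W_\Lambda,a^*_{x,j}(f)]=\langle g_j,f\rangle\,w^\Lambda_{x,j}
 \quad\text{with }w^\Lambda_{x,j}:=\ii[W_\Lambda,a^*_{x,j}(g_j)],
\]
and $\|w^\Lambda_{x,j}\|\le C$. Thus \eqref{eq:Duhamel} gives, for
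$r\in\R$,
\begin{equation}\label{eq:br}
 b^{\Lambda,r}_{x,j}(f):=\alpha^\Lambda_r\big(a^*_{x,j}(f_{-r})\big)
 =a^*_{x,j}(f)+\int_0^r\langle g_j,f_{-s}\rangle\,
 \alpha^\Lambda_s(w^\Lambda_{x,j})\dd s .
\end{equation}
For $f\in\Cc$ the kernel $s\mapsto\langle g_j,f_{-s}\rangle$ is a
Schwartz function. Hence the limits $b^{\Lambda,\pm}_{x,j}(f)$ for
$r\to\pm\infty$ exist, and for every $n$ we have
\begin{equation}\label{eq:Tail}
 \big\|b^{\Lambda,\pm r}_{x,j}(f)-b^{\Lambda,\pm r'}_{x,j}(f)\big\|
 \le C_n(1+r)^{-n}\quad\text{for }0\le r\le r'\le\infty .
\end{equation}
We call $b^-$ the \emph{incoming} and $b^+$ the \emph{outgoing field}.
Since \eqref{eq:Tail} is uniform in $\Lambda$,
\begin{equation}\label{eq:Bulk}
 \big\|b^{\Lambda,\pm}_{x,j}(f)-\tau_xb^\pm_{0,j}(f)\big\|\to0
 \quad\text{as }\dist(x,\Z^d\setminus\Lambda)\to\infty .
\end{equation}
The maps $f\mapsto b^{\Lambda,\pm}_{x,j}(f)$ are linear and isometric,
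and the definition yields
$\alpha_t(b^\pm_{x,j}(f))=b^\pm_{x,j}(f_t)$. So $b^\pm_{x,j}(f)$ is
entire analytic, and $\alpha_{\ii\beta}$ maps it to
$b^\pm_{x,j}(\ee^{-\beta\nu}f)$. The violation of the KMS condition by
these fields is measured by the observables
\[
 D^\pm_j(f,B):=b^\pm_{0,j}(f)\,B-B\,b^\pm_{0,j}(\ee^{-\beta_j\nu}f).
\]
As test observables $B$ we use the set $\cT$ of odd polynomials in
local elements of $\fS$ and in operators $a^\#_{x,i}(f')$ with
$f'\in\Cc$. It is dense in the odd part of $\fA$. Finally, let $\fP_j$
be the $*$-algebra generated by all $b^+_{x,j}(f)$ and $b^-_{x,j}(f)$
with $x\in\Z^d$ and $f\in\Cc$.

\begin{proposition}[Reduction to the asymptotic fields]
\label{pr:Generate}
Assume (A1) and (A2).

(a) The algebra $\fP_j$ is dense in $\fK_j$, and $w_{x,j}\in\fK_j$.

(b) Let $\varphi$ be an even, translation-invariant state with
$\varphi(D^\pm_j(f,B))=0$ for both signs and all $j$, $f\in\Cc$, and
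$B\in\cT$. Then
\begin{equation}\label{eq:KMSj}
 \varphi(AB)=\varphi\big(B\,\alpha_{\ii\beta_j}(A)\big)
 \quad\text{for all }A\in\fP_j\text{ and }B\in\fA .
\end{equation}
If (A3) holds and all $\beta_j$ equal $\beta$, then
$\varphi\in\cG_\beta$.
\end{proposition}
\begin{proof}
Part (a): The definition of the fields shows $\fP_j\subset\fK_j$. By
\eqref{eq:br},
\begin{equation}\label{eq:InOut}
 b^+_{x,j}(f)-b^-_{x,j}(f)=\int_\R\langle g_j,f_{-s}\rangle\,
 \alpha_s(w_{x,j})\dd s .
\end{equation}
Fix $\chi\in\Cc$ with $\chi(0)=1$. By (A1) the function
$f(\nu)=\chi(\varepsilon\nu)/(2\pi\overline{g_j(\nu)})$ lies in $\Cc$.
For this choice the kernel in \eqref{eq:InOut} equals
$\varepsilon^{-1}k(s/\varepsilon)$ with a Schwartz function $k$ of
integral one. Letting $\varepsilon\to0$ we find that $w_{x,j}$ lies in
the closure of $\fP_j$. This closure is invariant under $\alpha$. By
\eqref{eq:br} with $r=\infty$ it therefore contains $a^*_{x,j}(f)$ for
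all $f\in\Cc$, and hence all of $\fK_j$.

Part (b): For even $B$ the operator $D^\pm_j(f,B)$ is odd. So
$\varphi(D^\pm_j(f,B))=0$ for all $B\in\fA$, and by translation
invariance \eqref{eq:KMSj} holds for $A=b^\pm_{x,j}(f)$. The complex
conjugate of this relation is \eqref{eq:KMSj} for
$A=b^\pm_{x,j}(\ee^{-\beta_j\nu}f)^*$, and $\ee^{-\beta_j\nu}f$ runs
through all of $\Cc$. If the relation holds for $A_1$ and $A_2$, then
\[
 \varphi(A_1A_2B)=\varphi\big(A_2B\,\alpha_{\ii\beta_j}(A_1)\big)
 =\varphi\big(B\,\alpha_{\ii\beta_j}(A_1A_2)\big).
\]
This proves \eqref{eq:KMSj}. For equal temperatures the same
computation covers the $*$-algebra generated by all $\fP_j$, which is
dense in $\fA$ by (a) and (A3).
\end{proof}

For the incoming fields the hypothesis in (b) is easy to verify.

\begin{lemma}[Incoming fields are thermal]\label{le:In}
For $f\in\Cc$, $B\in\fA$, and $t\ge0$ we have
\[
 \big|\overline\omega{}^\Lambda_t\big(D^-_j(f,B)\big)\big|
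 \le C(1+t)^{-1}+o(1),
\]
where $o(1)\to0$ for $|\Lambda|\to\infty$, uniformly in $t$ and $\rho$.
\end{lemma}
\begin{proof}
The initial state satisfies
\begin{equation}\label{eq:Partial}
 \omega_0\big(a^*_{x,j}(f)B\big)
 =\omega_0\big(B\,a^*_{x,j}(\ee^{-\beta_j\nu}f)\big)
 \quad\text{for all }f\in\Cc,\ B\in\fA .
\end{equation}
To see this, let $B$ be the product of some $A\in\fS$ and a bath
operator. For even $A$ the claim is the KMS property of
$\sigma^{\mathrm B}$, and for odd $A$ both sides vanish.

In $\omega^\Lambda_t(\tau_xD^-_j(f,B))$ we now replace
$\tau_xb^-_{0,j}$ by $b^{\Lambda,-t}_{x,j}$. By \eqref{eq:Tail} and
\eqref{eq:Bulk} the error, averaged over $x\in\Lambda$, obeys the
asserted bound. Because of
$\alpha^\Lambda_t(b^{\Lambda,-t}_{x,j}(f))=a^*_{x,j}(f_t)$, the new
expression vanishes by \eqref{eq:Partial}, applied to $f_t$ and
$\alpha^\Lambda_t(\tau_xB)$.
\end{proof}

The last lemma of this section says that a packet which has been
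emitted almost anticommutes with odd observables at later times.

\begin{lemma}[Causality]\label{le:Causal}
For $f\in\Cc$, $B\in\cT$, and $0\le t\le r$ we have
\[
 \big\|\{b^{\Lambda,r}_{y,j}(f)^\#,\alpha^\Lambda_t(\tau_xB)\}\big\|
 \le C\,(1+t+|x{-}y|)^{-d-2}.
\]
\end{lemma}
\begin{proof}
If $|x{-}y|\le t$, we replace $r$ by $t$, which produces an admissible
error by \eqref{eq:Tail}. What remains is the norm of
$\{a^*_{y,j}(f_{-t})^\#,\tau_xB\}$. By the anticommutation relations
this operator is a finite sum of bounded terms, each containing a
factor $\langle f',f_{-t}\rangle$ or its conjugate, where $f'$ is one
of the functions occurring in $B$. These factors decay faster than any
power of $t$.

If $|x{-}y|>t$, we replace $r$ by $r'=\min\{r,\,t+|x{-}y|/(2v)\}$. The
error is either zero or admissible by \eqref{eq:Tail}. What remains is
the norm of
$\{\alpha^\Lambda_{r'-t}(a^*_{y,j}(f_{-r'}))^\#,\tau_xB\}$, which is at
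most $C\ee^{-|x-y|/2}$ by \eqref{eq:LR}.
\end{proof}

\section{An entropic proof of the approach to equilibrium}
\label{s:Main}

\subsection{The entropy method for classical Markov processes}
\label{su:Holley}

The classical model for our theorem is Holley's result \cite{Hol71} on
reversible spin-flip processes. Consider such a process in a box
$\Lambda$, with Gibbs measure $\pi$ and with rates $c_x(\xi)$ for the
flip $\xi\mapsto\xi^x$. Its law $p$ satisfies
\[
 -\frac{\mathrm d}{\mathrm dt}\cH(p|\pi)=\frac12\sum_{x\in\Lambda}
 \sum_\xi\big(c_x(\xi)p(\xi)-c_x(\xi^x)p(\xi^x)\big)
 \log\frac{c_x(\xi)p(\xi)}{c_x(\xi^x)p(\xi^x)} .
\]
The contribution of $x$ is nonnegative and vanishes exactly if $p$
obeys the Gibbs relation at $x$. As $0\le\cH(p|\pi)\le C|\Lambda|$, the
average contribution is integrable in time, uniformly in $\Lambda$.
This is why translation-invariant limit points are Gibbs measures at
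every temperature.

Under Hamiltonian dynamics the relative entropy with respect to the
equilibrium is constant, so there is no such identity. We will produce
the dissipation ourselves, by auxiliary Lindblad flows that act only on
particles which have already left the system.

\subsection{Entropy production for approximate eigenoperators}
\label{su:Matrix}

In this subsection all operators are matrices, and
$\langle A,B\rangle=\Tr(A^*B)$. We fix $\theta\in\R$, set
$c=\cosh(\theta/2)$, and define
\begin{align*}
 \cM_Q\rho&:=\ee^{-\theta/2}\big(2Q\rho Q^*-\{Q^*Q,\rho\}\big)
 +\ee^{\theta/2}\big(2Q^*\rho Q-\{QQ^*,\rho\}\big),\\
 E(Q,B)&:=\ee^{\theta/2}QB-\ee^{-\theta/2}BQ .
\end{align*}
If $[Q,\log\sigma]=\theta Q$, then $\cM_Q$ is one of the building
blocks with detailed balance in \cite{MiM17}. Wave packets fulfill this
relation only approximately. The next result shows that the gradient
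structure is stable under such errors. Related bounds, in which the
entropy production of a Lindblad equation controls the violation of
detailed balance by a state, are used in \cite{BCV25} to study
metastability.

\begin{proposition}[Entropy production]\label{pr:EP}
For positive definite density matrices $\rho,\sigma$ and matrices $Q,B$
with $\|B\|\le1$ we have
\[
 -\Tr\big((\cM_Q\rho)(\log\rho-\log\sigma)\big)\ \ge\
 \frac1c\,\big|\Tr\rho E(Q,B)\big|^2
 -c\,\big\|[Q,\log\sigma]-\theta Q\big\|^2 .
\]
\end{proposition}
\begin{proof}
Let $\lm(a,b)=(a-b)/(\log a-\log b)$ be the logarithmic mean. In an
eigenbasis of $\rho$ with eigenvalues $\varrho_k$, the tilted
Kubo--Mori operator of \cite[Sec.\,3.2]{MiM17} is given by
\[
 (\cD A)_{kl}=\lm\big(\ee^{\theta/2}\varrho_k,
 \ee^{-\theta/2}\varrho_l\big)A_{kl}.
\]
It is positive, and $\lm(a,b)\le(a+b)/2$ implies
\begin{equation}\label{eq:Dbound}
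 \langle A,\cD A\rangle\le\tfrac12\ee^{\theta/2}\Tr(\rho AA^*)
 +\tfrac12\ee^{-\theta/2}\Tr(\rho A^*A)\le c\|A\|^2 .
\end{equation}
Set $G=[Q,\log\rho]-\theta Q$ and $R=[Q,\log\sigma]-\theta Q$. From
$G_{kl}=(\log\varrho_l-\log\varrho_k-\theta)Q_{kl}$ we obtain the
generalized miracle identity of \cite{MiM17},
\[
 \cD G=\ee^{-\theta/2}Q\rho-\ee^{\theta/2}\rho Q .
\]
It shows $\cM_Q\rho=-[Q^*,\cD G]-[Q^*,\cD G]^*$. Since
$[Q,\log\rho-\log\sigma]=G-R$, the left-hand side of the assertion
equals
\[
 2\,\mathrm{Re}\,\langle G-R,\cD G\rangle
 \ \ge\ \langle G,\cD G\rangle-\langle R,\cD R\rangle .
\]
The same identity gives $\Tr\rho E(Q,B)=-\langle B^*,\cD G\rangle$. By
the Cauchy--Schwarz inequality and \eqref{eq:Dbound} we get
$|\Tr\rho E(Q,B)|^2\le c\langle G,\cD G\rangle$. Applying
\eqref{eq:Dbound} to $R$ finishes the proof.
\end{proof}

We now run many of these flows one after the other. The point of the
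following statement is that \eqref{eq:Triang} involves only the indices
$l\le k$. Nothing is assumed about the commutators with $l>k$, over
which we have no control in the application.

\begin{proposition}[Successive damping]\label{pr:Damp}
Let $\rho$ and $\sigma>0$ be density matrices, and let $Y$ be a finite
set. For $k=1,\dots,K$ and $x\in Y$ let $Q_{k,x}$ and $B_{k,x}$ be
matrices with $\|B_{k,x}\|\le1$ and
$\|[Q_{k,x},\log\sigma]-\theta Q_{k,x}\|\le\kappa$. Assume that the
operators $E_{k,x}=E(Q_{k,x},B_{k,x})$ satisfy
\begin{equation}\label{eq:Triang}
 2c\sum_{l\le k}\sum_{y\in Y}\|Q_{l,y}\|
 \Big(\big\|[Q_{l,y},E_{k,x}]\big\|+\big\|[Q^*_{l,y},E_{k,x}]\big\|\Big)
 \le L\quad\text{for all }k,x .
\end{equation}
Then, for every $\ell>0$,
\[
 \frac1{K|Y|}\sum_{k,x}\big|\Tr\rho E_{k,x}\big|\ \le\
 \Big(\frac{c\,\cH(\rho|\sigma)}{\ell K|Y|}\Big)^{1/2}+c\kappa+L\ell .
\]
\end{proposition}
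\begin{proof}
By continuity we may assume $\rho>0$. Define $\rho(u)$ for
$0\le u\le K\ell$ by $\rho(0)=\rho$ and
\[
 \frac{\mathrm d}{\mathrm du}\rho(u)=\sum_{y\in Y}\cM_{Q_{k,y}}\rho(u)
 \quad\text{for }u\in I_k:=[(k{-}1)\ell,k\ell].
\]
These are Lindblad equations, so $\rho(u)$ remains a positive definite
density matrix. We integrate Proposition \ref{pr:EP} and use
$\cH(\rho(K\ell)|\sigma)\ge0$ to find
\[
 \sum_{k,x}\int_{I_k}\big|\Tr\rho(u)E_{k,x}\big|^2\dd u
 \ \le\ c\,\cH(\rho|\sigma)+c^2\kappa^2\,\ell K|Y| .
\]
By Jensen's inequality, the average of $|\Tr\rho(u)E_{k,x}|$ over $k$,
$x$, and $u\in I_k$ is bounded by the first two terms of the assertion.

It remains to compare $\rho(u)$ with $\rho$. The adjoint of $\cM_Q$ is
\[
 \cM_Q^*E=\ee^{-\theta/2}\big(Q^*[E,Q]+[Q^*,E]Q\big)
 +\ee^{\theta/2}\big(Q[E,Q^*]+[Q,E]Q^*\big).
\]
Up to time $u\in I_k$ only the generators with $l\le k$ have acted,
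each for a time of at most $\ell$. So \eqref{eq:Triang} gives
$|\Tr(\rho(u)-\rho)E_{k,x}|\le L\ell$.
\end{proof}

\subsection{The outgoing fields}
\label{su:Out}

We return to the lattice system. A finite sequence
$0\le t_1<\dots<t_K$ is called \emph{separated} if $t_{k+1}-t_k\ge1$
for all $k$. The following estimate is the core of the paper. It holds
for arbitrary $\beta_1,\dots,\beta_m$.

\begin{proposition}[Entropy estimate for outgoing fields]\label{pr:Out}
Assume (A1) and (A2), and fix $j$, $f\in\Cc$, $B\in\cT$, and
$\varepsilon>0$. Then there is a constant $C_\varepsilon$ such that
\[
 \frac1K\sum_{k=1}^K\big|\overline\omega{}^\Lambda_{t_k}
 \big(D^+_j(f,B)\big)\big|\ \le\ \varepsilon
 +C_\varepsilon\Big(\frac{1+S_\Lambda(t_K)}K\Big)^{1/3}
\]
for all cubes with $|\Lambda|\ge C_\varepsilon$, all even states
$\rho$, and all separated sequences $t_1,\dots,t_K$.
\end{proposition}
\begin{proof}
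We may assume $\|B\|\le1$. We omit the index $j$ on fields and set
\[
 T=t_K,\qquad\ell=\Big(\frac{1+S_\Lambda(T)}K\Big)^{1/3},\qquad
 Y=\{x\in\Lambda\;|\;\tau_xB\in\fA_\Lambda\}.
\]
In Steps 1 and 2 we suppose that $f$ is supported in an interval
$I=[\nu_0-\eta,\nu_0+\eta]$. With $\theta=\beta_j\nu_0$ and the notation
of Section \ref{su:Matrix} we will show
\begin{equation}\label{eq:Narrow}
 \frac1{K|\Lambda|}\sum_{k=1}^K\sum_{x\in Y}
 \big|\omega^\Lambda_{t_k}\big(E(b^{\Lambda,+}_x(f),\tau_xB)\big)\big|
 \ \le\ c\beta_j\eta\|f\|+C\ell .
\end{equation}

\emph{Step 1: Transport to the final time.} For $x\in Y$ we define the
following elements of $\fA_\Lambda$:
\[
 Q_{k,x}=a^*_x(f_{t_k-T}),\qquad
 B_{k,x}=\alpha^\Lambda_{t_k-T}(\tau_xB),\qquad
 E_{k,x}=E(Q_{k,x},B_{k,x}).
\]
For $l\le k$ we have
\begin{equation}\label{eq:Back}
 \alpha^\Lambda_{T-t_l}(Q_{l,y})=b^{\Lambda,T-t_l}_y(f),\qquad
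 \alpha^\Lambda_{T-t_l}(B_{k,x})=\alpha^\Lambda_{t_k-t_l}(\tau_xB).
\end{equation}
We take $l=k$ and $y=x$ and use
$\omega_T^\Lambda=\omega^\Lambda_{t_k}\circ\alpha^\Lambda_{T-t_k}$,
\eqref{eq:Tail}, and $T-t_k\ge K-k$. This gives
\begin{equation}\label{eq:Transport}
 \big|\omega^\Lambda_T(E_{k,x})-\omega^\Lambda_{t_k}
 \big(E(b^{\Lambda,+}_x(f),\tau_xB)\big)\big|\le C(1+K-k)^{-2}.
\end{equation}
Next we apply Lemma \ref{le:Causal} with $t=t_k-t_l$ and $r=T-t_l$ to
\eqref{eq:Back}. Moreover, $\{Q_{l,y},Q_{k,x}\}=0$ and
$\{Q^*_{l,y},Q_{k,x}\}=\delta_{xy}\langle f,f_{t_k-t_l}\rangle$. Hence
\[
 \big\|\{Q^\#_{l,y},B_{k,x}\}\big\|+\big\|\{Q^\#_{l,y},Q_{k,x}\}\big\|
 \le C\,(1+k-l+|x{-}y|)^{-d-2}\quad\text{for }l\le k .
\]
The right-hand side is summable over $l\le k$ and $y\in\Z^d$. Because
of $[A,A_1A_2]=\{A,A_1\}A_2-A_1\{A,A_2\}$, condition \eqref{eq:Triang}
holds with a constant $L$ that is independent of $\Lambda$, $K$, and
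the times.

\emph{Step 2: Restriction to a matrix algebra.} Consider
finite-dimensional spaces $\fk=\fk_1\oplus\fk_2$ with
$\fk_1\subset\mathrm L^2(I)$ and $\fk_2\subset\mathrm L^2(\R\setminus I)$
such that $\fk_1$ contains all $f_{t_k-T}$. Let $\fM$ be the
$*$-algebra generated by $\fS_\Lambda$ and the $a_{x,i}(f')$ with
$x\in\Lambda$, $1\le i\le m$, and $f'\in\fk$. It is a full matrix
algebra and contains all $Q_{k,x}$. As $\fk$ varies, these algebras
form a directed family whose union is dense in $\fA_\Lambda$. There are
only finitely many $B_{k,x}$. So we can choose $\fk$ and replace the
$B_{k,x}$ by elements of the unit ball of $\fM$ in such a way that each
$E_{k,x}$ changes by at most $1/K$ in norm and \eqref{eq:Triang} holds
with $L+1$.

Let $\rho_T$ and $\sigma$ be the density matrices of $\omega^\Lambda_T$
and $\sigma^0$ on $\fM$. Monotonicity of the relative entropy gives
$\cH(\rho_T|\sigma)\le|\Lambda|S_\Lambda(T)$. The restriction of a
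quasi-free state is quasi-free with the compressed density. Thus, with
the orthogonal projection $\Pi$ onto $\fk$ and the second quantization
$\mathrm d\Gamma_{x,i}$ in the bath $(x,i)$, we have
\[
 \log\sigma=\text{const}-\sum_{x,i}\beta_i\,\mathrm d\Gamma_{x,i}(h_i),
 \quad\text{where }\
 (1+\ee^{\beta_ih_i})^{-1}=\Pi\,(1+\ee^{\beta_i\nu})^{-1}\big|_{\fk}.
\]
The last operator leaves $\fk_1$ invariant, and its spectrum on $\fk_1$
lies in the image of $I$ under the Fermi function. Hence $h_j$ leaves
$\fk_1$ invariant and has its spectrum there in $I$. It follows that
\[
 \big\|[Q_{k,x},\log\sigma]-\theta Q_{k,x}\big\|
 =\beta_j\big\|(h_j-\nu_0)f_{t_k-T}\big\|\le\beta_j\eta\|f\| .
\]
Proposition \ref{pr:Damp} and $|Y|\le|\Lambda|$ now give
\[
 \frac1{K|\Lambda|}\sum_{k,x}\big|\omega^\Lambda_T(E_{k,x})\big|
 \le\Big(\frac{c\,S_\Lambda(T)}{\ell K}\Big)^{1/2}
 +c\beta_j\eta\|f\|+(L{+}1)\ell+\frac1K .
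\]
We have $S_\Lambda(T)/K\le\ell^3$ and $1/K\le\ell$. Together with
\eqref{eq:Transport} this proves \eqref{eq:Narrow}.

\emph{Step 3: General wave packets.} Let $f\in\Cc$ be arbitrary and
$0<\eta\le1$. With a smooth partition of unity we write
$f=\sum_nf^n$, where $|f^n|\le|f|$ and $f^n$ is supported in
$[(n{-}1)\eta,(n{+}1)\eta]$. In this step $C_f$ denotes constants that
do not depend on $\eta$. At most $C_f/\eta$ pieces are nonzero, and
$\|f^n\|\le C_f\eta^{1/2}$. So, as in the proof of the Weyl--von
Neumann theorem,
\begin{equation}\label{eq:WvN}
 \sum_n\eta\|f^n\|\le C_f\,\eta^{1/2}.
\end{equation}
For the nonzero pieces the numbers $\theta_n=\beta_jn\eta$ satisfy
$|\theta_n|\le C_f$. Writing $b=b^{\Lambda,+}_x$ and $B_x=\tau_xB$, and
forming $E$ with $\theta=\theta_n$, we have
\[
 b(f^n)B_x-B_x\,b(\ee^{-\beta_j\nu}f^n)
 =\ee^{-\theta_n/2}E\big(b(f^n),B_x\big)
 +B_x\,b\big((\ee^{-\theta_n}-\ee^{-\beta_j\nu})f^n\big).
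\]
The last term has norm at most $C_f\eta\|f^n\|$. We sum over $n$ and
use \eqref{eq:Narrow} for each piece. With \eqref{eq:WvN} we obtain
\[
 \frac1{K|\Lambda|}\sum_{k}\sum_{x\in Y}\big|\omega^\Lambda_{t_k}
 \big(b^{\Lambda,+}_x(f)B_x-B_x\,b^{\Lambda,+}_x(\ee^{-\beta_j\nu}f)
 \big)\big|\le C_f\,\eta^{1/2}+C(\eta)\,\ell .
\]
Fix $\eta$ with $C_f\eta^{1/2}\le\varepsilon/2$. By \eqref{eq:Bulk} and
$|Y|/|\Lambda|\to1$, replacing $b^{\Lambda,+}_x$ by $\tau_xb^+_0$ and
$Y$ by $\Lambda$ changes the left-hand side by at most $\varepsilon/2$
if $\Lambda$ is large.
\end{proof}

\subsection{Convergence to the KMS states}
\label{su:Main}

For baths of equal temperature $S_\Lambda$ is bounded, and the
preceding results combine to give the main theorem.

\begin{theorem}[Approach to equilibrium]\label{th:Main}
Assume (A1)--(A3), and let all baths have the inverse temperature
$\beta>0$.

(1) For every weak$^*$ open set $\cU\supset\cG_\beta$ there is
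$M<\infty$ with the following property. For every cube with
$|\Lambda|\ge M$ and every even state $\rho$ of $\fS$, the set
\[
 \big\{\,t\ge0\;\big|\;\overline\omega{}^\Lambda_t\notin\cU\,\big\}
\]
can be covered by $M$ intervals of length $2$.

(2) If $\rho$ is even and translation invariant, then every weak$^*$
limit point of $\omega_t$ for $t\to\infty$ belongs to $\cG_\beta$.
\end{theorem}
\begin{proof}
Let $\mathcal Z\subset\fA$ consist of all odd elements, all differences
$\tau_yA-A$, and all $D^\pm_j(f,B)$ with $f\in\Cc$ and $B\in\cT$. By
Proposition \ref{pr:Generate}, a state that vanishes on $\mathcal Z$
lies in $\cG_\beta$. We claim:
\begin{quote}
For $F\in\mathcal Z$ and $\varepsilon>0$ there is $M_0$ such that, for
$|\Lambda|\ge M_0$ and every $\rho$, a separated sequence of times with
$|\overline\omega{}^\Lambda_{t_k}(F)|>\varepsilon$ has at most $M_0$
terms.
\end{quote}
For odd $F$ there are no such times. The same is true for
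$F=\tau_yA-A$ and large $\Lambda$. For $F=D^-_j(f,B)$ and large
$\Lambda$ these times are bounded by Lemma \ref{le:In}. For
$F=D^+_j(f,B)$ we use Proposition \ref{pr:Out} with $\varepsilon/2$ and
Lemma \ref{le:Budget}. They give
$\varepsilon\le\varepsilon/2+CK^{-1/3}$, which bounds $K$.

For (1) we note that the states outside $\cU$ form a compact set, which
is covered by the open sets $\{\varphi\,|\,|\varphi(F)|>\varepsilon\}$
with $F\in\mathcal Z$ and $\varepsilon>0$. We pass to a finite subcover
and apply the claim to each of its members. For each member we choose a
separated sequence of maximal length among the times in question. Every
other such time has distance less than $1$ from one of its terms.

For (2) suppose that a limit point $\varphi$ is not in $\cG_\beta$.
Then $|\varphi(F)|>\varepsilon$ for some $F\in\mathcal Z$ and
$\varepsilon>0$. So there is a separated sequence of more than $M_0$
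times with $|\omega_{t_k}(F)|>\varepsilon$. These finitely many
inequalities persist for $\overline\omega{}^\Lambda_{t_k}$ if $\Lambda$
is large, in contradiction to the claim.
\end{proof}

Assumption (A3) was used only in the last sentence of Proposition
\ref{pr:Generate}. Without it, the limit points still satisfy
\eqref{eq:KMSj}. They are therefore KMS states on the subalgebra
generated by $\fK_1,\dots,\fK_m$.

\section{Heat baths with different temperatures}
\label{s:Clausius}

In \cite[Sec.\,5.2]{MiM17} a quantum system is coupled to several heat
baths through Lindblad terms, in such a way that energy is conserved
and entropy is produced. For the Hamiltonian dynamics the entropy
production of a steady state is known to be nonnegative \cite{JaP01}.
Strict positivity is harder. For localized contacts it was shown at
weak coupling in \cite{JaP02} and in a generic sense in \cite{JaP07}.
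Proposition \ref{pr:Out} gives it for extended systems and every
coupling strength.

\subsection{Balance of energy and entropy}

In this section we assume in addition that
$\nu g_j\in\mathrm L^2(\R)$ for all $j$. Let $\delta_j$ generate the
free evolution of the baths of type $j$. Then all $\Phi(X)$ lie in the
domain of $\delta_j$, and
\[
 J_j=\sum_{X\ni0}|X|^{-1}\delta_j\Phi(X)
\]
is the heat current per site out of these baths. In finite volume we
have the balance laws
\begin{align}
 \omega^\Lambda_T(W_\Lambda)-\omega_0(W_\Lambda)
 &=\sum_j\int_0^T\omega^\Lambda_t(\delta_jW_\Lambda)\dd t,
 \label{eq:BalE}\\
 |\Lambda|\big(S_\Lambda(T)-S_\Lambda(0)\big)
 &=-\sum_j\beta_j\int_0^T\omega^\Lambda_t(\delta_jW_\Lambda)\dd t .
 \label{eq:BalS}
\end{align}
The first follows by differentiation. The second is the entropy balance
equation of \cite{JaP01,JaP03}, since $-\sum_j\beta_j\delta_j$
generates the modular group of $\sigma^0$.

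Now let $\rho$ be even and translation invariant. Then
$|\Lambda|^{-1}\omega^\Lambda_t(\delta_jW_\Lambda)$ converges boundedly
to $\omega_t(J_j)$, and \eqref{eq:BalS} yields
\begin{equation}\label{eq:Slim}
 0\le\limsup_{|\Lambda|\to\infty}S_\Lambda(T)
 \le\log N-\sum_j\beta_j\int_0^T\omega_t(J_j)\dd t .
\end{equation}
A \emph{steady state} is a weak$^*$ limit $\varphi$ of
$T_n^{-1}\int_0^{T_n}\omega_t\dd t$ with $T_n\to\infty$. It is even and
invariant under $\alpha$ and under translations. By \eqref{eq:BalE} and
\eqref{eq:Slim},
\[
 \sum_j\varphi(J_j)=0\qquad\text{and}\qquad
 \Ep(\varphi):=-\sum_j\beta_j\varphi(J_j)\ge0 .
\]

\subsection{Strict positivity of the entropy production}

We say that the baths $i$ and $j$ are \emph{in contact} if
$\fK_i\cap\fK_j$ contains an observable that is not conserved by
$\alpha$.

\begin{theorem}[Strict second law]\label{th:Clausius}
Assume (A1)--(A3) and $\nu g_1,\dots,\nu g_m\in\mathrm L^2(\R)$. If two
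baths with $\beta_i\ne\beta_j$ are in contact, then $\Ep(\varphi)>0$
for every steady state $\varphi$. In particular, for $m=2$ a nonzero
heat current flows from the hotter to the colder baths.
\end{theorem}
\begin{proof}
Suppose $\Ep(\varphi)=0$. We apply Proposition \ref{pr:Out} with
$K=\lfloor T_n\rfloor$ and $t_k=u+k-1$, where $u\in[0,1]$. We let
$|\Lambda|\to\infty$, average over $u$, and let $n\to\infty$. The
right-hand side of \eqref{eq:Slim} at $T=t_K$ is $o(K)$, uniformly in
$u$. Hence $|\varphi(D^+_l(f,B))|\le\varepsilon$ for every
$\varepsilon>0$ and all $l$, $f$, and $B$. Lemma \ref{le:In} gives
$\varphi(D^-_l(f,B))=0$. So \eqref{eq:KMSj} holds, and the restriction
of $\varphi$ to $\fK_l$ is a $\beta_l$-KMS state for every $l$.

Next we show that $\varphi$ is faithful. If $\varphi(X^*X)=0$ and
$A\in\fP_l$, then \eqref{eq:KMSj} and the Cauchy--Schwarz inequality
give
\[
 \varphi(A^*X^*XA)=\varphi\big(X^*XA\,\alpha_{\ii\beta_l}(A^*)\big)=0 .
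\]
By (A3) the closed left ideal $\{X\,|\,\varphi(X^*X)=0\}$ is therefore
two-sided. It is trivial because $\fA$, an inductive limit of full
matrix algebras, is simple.

Finally let $A\in\fK_i\cap\fK_j$. Since $\varphi$ is stationary, there
are finite positive measures $\mu$ and $\mu'$ with
$\varphi(A^*\alpha_t(A))=\int\ee^{\ii t\nu}\dd\mu$ and
$\varphi(\alpha_t(A)A^*)=\int\ee^{\ii t\nu}\dd\mu'$. The two KMS
conditions say that
$\mathrm d\mu'=\ee^{-\beta_i\nu}\mathrm d\mu=\ee^{-\beta_j\nu}\mathrm d\mu$,
see \cite[Prop.\,5.3.14]{BrR97}. Thus $\mu$ is concentrated at $0$, and
\[
 \varphi\big((\alpha_t(A)-A)^*(\alpha_t(A)-A)\big)
 =\int|\ee^{\ii t\nu}-1|^2\dd\mu=0 .
\]
By faithfulness $A$ is conserved, so the two baths are not in contact.
For $m=2$ the last assertion follows from
$\Ep(\varphi)=(\beta_2-\beta_1)\varphi(J_1)$.
\end{proof}

\section{Applications and examples}
\label{s:Exa}

Theorem \ref{th:Main} reduces the long-time behavior to the static
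question of describing $\cG_\beta$. We first check that the classical
answers to this question remain valid in the presence of the baths, and
then turn to concrete models. All $\beta_j$ equal $\beta$ unless stated
otherwise.

\subsection{Convergence to a single state}
\label{su:Unique}

Let $A\in\fA$ be local, even, and Hermitian, and let $A_\Lambda$ be the
sum of the $\tau_xA$ over all $x\in\Lambda$ with
$\tau_xA\in\fA_\Lambda$. The pressure in the direction $A$ is
\[
 p_A(s)=\limsup_{|\Lambda|\to\infty}p_\Lambda(s),\qquad
 p_\Lambda(s)=\frac1{|\Lambda|}\log
 Z_{\sigma^0_\Lambda}(W_\Lambda+sA_\Lambda).
\]
It is finite and convex, because by \eqref{eq:Pert} the function
$\log Z_\varphi(P)$ is the maximum of
$-\beta\psi(P)-\cH(\psi|\varphi)$ over all states $\psi$.

\begin{corollary}[Thermalization]\label{co:Therm}
Assume (A1)--(A3), and let $\rho$ be even and translation invariant.

(a) If $p_A$ is differentiable at $0$, then
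$\lim_{t\to\infty}\omega_t(A)=-p_A'(0)/\beta$.

(b) If $d=1$, then $\omega_t$ converges weakly$^*$ to the unique
$\beta$-KMS state of $\alpha$.

(c) In any dimension $\omega_t$ converges weakly$^*$ to the unique
element of $\cG_\beta$, provided that
\begin{equation}\label{eq:HighT}
 \sum_{X\ni0,\ |X|\ge2}\big(\ee^{\beta\|\Phi(X)\|}-1\big)\,\ee^{2|X|}<1 .
\end{equation}
\end{corollary}

Condition \eqref{eq:HighT} does not restrict the one-site terms. So for
one-site couplings it is independent of $\lambda$.

\begin{proof}
Let $\varphi$ be a $\beta$-KMS state of $\alpha$. Let $P_\Lambda$ be
the sum of all $\Phi(X)$ for which $X$ meets both $\Lambda$ and its
complement. The perturbation of $\alpha$ by $-P_\Lambda$ agrees with
$\alpha^\Lambda$ on $\fA_\Lambda$. Hence
$\varphi'=\varphi^{-P_\Lambda}$ restricts to $\sigma_\Lambda$. By
\eqref{eq:Pert} we have $\cH(\varphi|\varphi')+\cH(\varphi'|\varphi)
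=\beta\varphi'(P_\Lambda)-\beta\varphi(P_\Lambda)$, and therefore
\begin{equation}\label{eq:Surface}
 \cH_\Lambda(\varphi|\sigma_\Lambda)+\cH_\Lambda(\sigma_\Lambda|\varphi)
 \le2\beta\|P_\Lambda\|\le C|\Lambda|^{1-1/d}.
\end{equation}

Part (a): Let $\varphi\in\cG_\beta$. We use \eqref{eq:Pert} for the
perturbations of $\sigma^0_\Lambda$ by $W_\Lambda+sA_\Lambda$ and by
$W_\Lambda$, with $\psi$ the restriction of $\varphi$, and subtract.
The first relative entropy on the left is nonnegative and the second is
bounded by \eqref{eq:Surface}. Thus
\begin{equation}\label{eq:Tangent}
 p_\Lambda(s)-p_\Lambda(0)\ge-\beta s\,\varphi(A)-o(1)
 \quad\text{for }|\Lambda|\to\infty .
\end{equation}
So $-\beta\varphi(A)$ is a subgradient of $p_A$ at $0$, and Theorem
\ref{th:Main}(2) gives the claim.

Part (b): We follow Araki \cite{Ara75}. If there were two KMS states,
there would be two disjoint ones $\varphi_1$ and $\varphi_2$, see
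\cite[Thm.\,5.3.30]{BrR97}. Then $\|\varphi_1-\varphi_2\|=2$. So for
each $\varepsilon>0$ there are an interval $\Lambda$ and a projection
$\Pi\in\fA_\Lambda$ with $\varphi_1(\Pi)<\varepsilon$ and
$\varphi_2(1-\Pi)<\varepsilon$. One of the projections $\Pi$ and
$1-\Pi$ has weight at least $1/2$ under $\sigma_\Lambda$. Restriction
to the algebra spanned by them gives
$\cH_\Lambda(\sigma_\Lambda|\varphi_i)\ge
\frac12\log(1/\varepsilon)-\log2$ for $i=1$ or $i=2$. For small
$\varepsilon$ this contradicts \eqref{eq:Surface}.

Part (c): Let $\sigma^1$ be the perturbation of $\sigma^0_\Lambda$ by
the one-site terms. It is a product of even one-site states, and its
dynamics preserves each site. Denote by $U_\iota$, with supports
$X_\iota$, the remaining terms $\Phi(X)$ and the terms $s\tau_xA$. Up
to a factor independent of $s$, the function
$\exp(|\Lambda|p_\Lambda(s))$ equals
$Z_{\sigma^1}(\sum_\iota U_\iota)$. In the series \eqref{eq:Dyson} we
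collect the terms in which exactly the $U_\iota$ from a given index set
occur. The resulting weight is entire in $s$ and factorizes over the
connected components of the family of supports. Its modulus is at most
$\prod_\iota(\ee^{\beta\|U_\iota\|}-1)$. By \eqref{eq:HighT} there is
$s_0>0$ such that
\[
 \sup_x\sum_{\iota:\,X_\iota\ni x}\big(\ee^{\beta\|U_\iota\|}-1\big)\,
 \ee^{2|X_\iota|}\le1\quad\text{for complex }|s|<s_0 .
\]
This is the usual sufficient condition for the convergence of the
cluster expansion \cite{KoP86}. So $p_\Lambda(s)-p_\Lambda(0)$ is
analytic and bounded on $|s|<s_0$, uniformly in $\Lambda$. In
particular $p_\Lambda(s)-p_\Lambda(0)\le sp_\Lambda'(0)+Cs^2$ for small
real $s$. Comparison with \eqref{eq:Tangent} shows
$p_\Lambda'(0)\to-\beta\varphi(A)$ for every $\varphi\in\cG_\beta$. As
$A$ was arbitrary, $\cG_\beta$ has only one element.
\end{proof}

\subsection{Fermions and spins with one-site couplings}
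\label{su:Models}

In the following examples the system Hamiltonian $H$ is given by an
arbitrary even, translation-invariant interaction of finite range in
$\fS$. The coupling is $\lambda\sum_xV_x$ with any $\lambda\ne0$. We
abbreviate $a_{x,j}=a_{x,j}(g_j)$. For the $g_j$ one may take
Gaussians. To verify (A3) it suffices to generate $\fS$ from the bath
operators and the $w_{x,j}\in\fK_j$, using also the dynamics if needed.

\emph{Interacting fermions with leads.} Let $q=1$, $m=q'$, and
\[
 V_x=\sum_j\big(c^*_{x,j}a_{x,j}+a^*_{x,j}c_{x,j}\big).
\]
Then $w_{x,j}=\ii\lambda c^*_{x,j}$, so (A3) holds for every $H$. This
covers the Hubbard model in any dimension and with any interaction
strength.

\emph{Spins with Kondo coupling.} Let $q'=0$ and $m=2$. Let
$\mathbf S_x$ be the irreducible spin at $x$ and $\mathbf s$ the vector
of Pauli matrices, and put
\[
 V_x=\sum_{i,j}(\mathbf S_x\cdot\mathbf s_{ij})\,a^*_{x,i}a_{x,j}.
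\]
The operators $\{w_{x,j},a_{x,i}\}=\ii\lambda\,\mathbf S_x\cdot\mathbf
s_{ij}$ generate the spin algebra at $x$. Again (A3) holds for every
$H$, for instance for the Heisenberg model.

\emph{A single coupling operator.} Let $q=2$, $q'=0$, and $m=1$, and
take $V_x=S^3_x\,a^*_{x,1}a_{x,1}$. As before, $S^3_x\in\fK_1$. Since
$\fK_1$ is closed and invariant, it also contains the time derivative
$\ii[H,S^3_x]$. For the Ising model
$H=-\sum_{|x-y|=1}S^3_xS^3_y-\Gamma\sum_xS^1_x$ with $\Gamma\ne0$ this
is a nonzero multiple of $S^2_x$, and (A3) follows. If a second bath is
coupled to $S^3_x$ in the same way, then the two baths are in contact.
So Theorem \ref{th:Clausius} applies when their temperatures differ.

In the first two examples (A3) persists if $H$ is replaced by
$H+s\sum_x\tau_xA$ with a local, even, Hermitian $A\in\fS$. A convex
function is differentiable outside a countable set. Hence, in every
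dimension, at every temperature, and for all but countably many values
of the field $s$, the expectation $\omega_t(A)$ converges to its
thermodynamic value $-p_A'(s)/\beta$ for all translation-invariant
initial states.

\subsection{Weak coupling after the long-time limit}
\label{su:Weak}

The Lindblad equation \eqref{eq:I.Lind} predicts relaxation to the
Gibbs state of $H$ alone. We recover this prediction with the limits in
the order that is relevant for a macroscopic body. Take one of the
models above, and assume that the isolated system has exactly one
translation-invariant $\beta$-KMS state $\varphi_\beta$. Then every
even, translation-invariant $\rho$ satisfies
\[
 \lim_{\lambda\to0}\ \limsup_{t\to\infty}\ \lim_{|\Lambda|\to\infty}
 \big|\overline\omega{}^\Lambda_t(A)-\varphi_\beta(A)\big|=0
 \quad\text{for all }A\in\fS .
\]
Indeed, for $\lambda\ne0$ all limit points in time are
translation-invariant KMS states by Theorem \ref{th:Main}. For
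$\lambda\to0$ the dynamics converges strongly to the uncoupled one,
because this is true in finite volume and the approximation by finite
volumes is uniform for $|\lambda|\le1$. Limit points of KMS states are
then KMS states of the uncoupled dynamics
\cite[Prop.\,5.3.25]{BrR97}. Their restriction to $\fS$ must be
$\varphi_\beta$.

\subsection{A form factor with a zero}
\label{su:Zero}

Finally we show that a single zero of a form factor can destroy the
conclusion of Theorem \ref{th:Main}. Take the first model of Section
\ref{su:Models} with $m=q'=1$ and a smooth $g$ satisfying $g(\nu_0)=0$.
Let
\[
 H=e\sum_xc^*_xc_x\quad\text{with }\
 e=\nu_0+\lambda^2\int_\R\frac{|g(\nu)|^2}{\nu-\nu_0}\dd\nu .
\]
Assumption (A2) holds. So does (A3), since differentiating
\eqref{eq:br} at $r=0$ shows $c_x^*\in\fK_1$. The dynamics at each site
is quasi-free, with the one-particle Hamiltonian
$(z,f)\mapsto(ez+\lambda\langle g,f\rangle,\ \lambda zg+\nu f)$ on
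$\C\oplus\mathrm L^2(\R)$. This operator has the eigenvector
$(1,-\lambda g/(\nu{-}\nu_0))$ with eigenvalue $\nu_0$. The occupation
number of this mode is conserved, and its initial expectation depends
on $\rho$. In a KMS state it equals $(1+\ee^{\beta\nu_0})^{-1}$. So
(A1) cannot be weakened to $g\ne0$ almost everywhere.

We do not know whether Theorem \ref{th:Main}(2) holds for initial
states without translation invariance. It would also be desirable to
obtain explicit rates in the regimes of Corollary
\ref{co:Therm}(b) and (c), and to extend the method to bosonic baths.

\end{document}
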